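\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry,booktabs,hyperref}
\usepackage{algorithm,algpseudocode}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\tT}{\mathrm{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{High-Dimensional Kernel Summation below the Coreset Bound\\
via Tensor Sketches and Crossing Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Slicing, random Fourier features and sampling evaluate a kernel sum in $\R^d$ up to an error $\eps$ with about $d\eps^{-2}$ operations per target point. Even the best coresets need $\Omega(1/\eps)$ terms.
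We reduce the cost per target to $O(d^{1+\eta}+\eps^{-0.745})$ for every $\eta>0$, and also to $O(d\eps^{-0.665})$, once the number of targets exceeds a fixed power of $1/\eps$.
This holds for arbitrary points and signed weights. It covers the Gaussian, Laplacian and Mat\'ern kernels and, on sets of bounded diameter, the Riesz and thin plate spline kernels.
The proof has two parts.
A multilevel tensor sketch turns the kernel sum into a few multilinear forms.
Then we show that any multilinear form with $D$ coefficients and low-dimensional arguments can be evaluated on a large batch with $O(D^{0.498})$ operations per input.
This is below the square-root cost of the classical method, which faster matrix multiplication alone cannot improve.
\end{abstract}

\section{Introduction}

The basic computational task of kernel methods is the evaluation of
\begin{equation}\label{eq:sum}
s_m=\sum_{n=1}^N w_nK(x_n,y_m),\qquad m=1,\dots,M,
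\end{equation}
for sources $x_n\in\R^d$, targets $y_m\in\R^d$, weights $w_n\in\R$ and a radial kernel $K(x,y)=F(\|x-y\|)$.
If an error $\eps\|w\|_1$ is allowed, many algorithms run in time linear in $N+M$. What separates them is the cost per point as a function of $d$ and $\eps$.
For multipole and Fourier methods, this cost is polylogarithmic in $1/\eps$ but exponential in $d$.
The slicing method of Hertrich \cite{H2024} removes the exponential dependence by averaging over random lines. Being a Monte Carlo method, it costs about $d\eps^{-2}$ per point.

We ask how far the exponent of $1/\eps$ can be lowered without bringing back the curse of dimensionality.
Our main result, Theorem~\ref{thm:main}, computes \eqref{eq:sum} with root mean square error $\eps\|w\|_1$ in
\begin{equation}\label{eq:intro}
O\Big(N+(M+\eps^{-C})\min\big\{d^{1+\eta}+\eps^{-0.745},\ d\,\eps^{-0.665}\big\}\Big)
\end{equation}
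operations. Here $\eta>0$ is arbitrary and $C$ depends only on $\eta$.
Thus, for large $M$, a budget of $dP$ operations per target gives the error $O(P^{-1.503})$, compared to $O(P^{-1/2})$ for slicing with $P$ directions.
Moreover, every accuracy down to $d^{-4/3}$ costs hardly more than reading the targets.
Table~\ref{tab:cmp} compares these bounds with earlier ones.

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
Method & One target at a time & Large batches\\
\midrule
Sampling, random Fourier features \cite{RR2007}, slicing \cite{H2024} & $d\eps^{-2}$ & $d+\eps^{-2}$\\
Coresets \cite{PT2020} & $d^{3/2}\eps^{-1}$ & $d+\sqrt d\,\eps^{-1}$\\
Theorem~\ref{thm:main}, first bound & & $d+\eps^{-32/43}$\\
Theorem~\ref{thm:main}, second bound & & $d\,\eps^{-486/731}$\\
\bottomrule
\end{tabular}
\caption{Operations per target for the Gaussian kernel, up to factors $\eps^{-\eta}$. In the last column, the earlier methods are also accelerated by fast matrix multiplication (Lemma~\ref{lem:thin}).}
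\label{tab:cmp}
\end{table}

The first part of the proof is analytic. We sum $P$ sampled sources exactly. The remainder has norm $P^{-1/2}$ in a space of tensors, and we approximate it by a sketch with $D$ features. The two errors multiply, so that the total error is about $(PD)^{-1/2}$.
The sketch is built such that its features are Kronecker products of short vectors. Hence it remains to evaluate fixed multilinear forms with about $D$ coefficients at many inputs.

The second part is algebraic. The classical method splits the arguments into two groups and multiplies matrices. It has to write down the Kronecker product of each group. This takes at least $\sqrt D$ operations per input, and $D^{2/3}$ for three arguments of equal size.
It leads to the exponents $4/5$ and $2/3$ in \eqref{eq:intro}, no matter how fast matrices can be multiplied.
We get below both by treating many inputs jointly. Their joint evaluation is written as a sum of two terms, and the two terms use different groupings of the arguments.

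\paragraph{Outline}
Section~\ref{sec:sketch} constructs the sketch and bounds its error.
Section~\ref{sec:forms} deals with the evaluation of multilinear forms.
Both are combined in Section~\ref{sec:summation}, which contains the main theorem and a relative error bound for the negative distance kernel.
Section~\ref{sec:concl} discusses what remains open.

\subsection*{Related Work}

\paragraph{Fast Kernel Summations}
The fast multipole method \cite{GR1987} and the fast Gauss transform \cite{GS1991} are designed for small $d$.
Quasi-Monte Carlo directions improve slicing, with rates or constants that depend on $d$ \cite{HJQ2024}.
Recent work speeds up the computation of random Fourier features \cite{MSW2026,W2026}, but their number remains of order $\eps^{-2}$.
Hashing methods \cite{CKNS2020,CS2017} address relative errors for small densities and also contain a factor $\eps^{-2}$.
Discrepancy methods reach the exponent one \cite{CKW2024,PT2020}, and for $d\le\eps^{-2}$ a coreset needs $\Omega(\sqrt d/\eps)$ points in the worst case \cite{PT2020}.
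We know of no published bound with an exponent below one and polynomial dependence on $d$.

\paragraph{Tensor Sketches}
Sketches for polynomial kernels were developed in \cite{AKK2020,PP2013}. We take from \cite{AKK2020} the idea of compressing a tensor power recursively. The use of differences between sketches of different sizes follows sparse grids and multi-index Monte Carlo \cite{HNT2016}.

\paragraph{Algebraic Algorithms}
The square-root method goes back to Paterson and Stockmeyer \cite{PS1973}. It was combined with matrix multiplication for multipoint evaluation by N\"usken and Ziegler \cite{NZ2004}.
The idea of splitting a tensor into summands that have low rank for different groupings underlies Hrube\v s' sum-of-squares identities \cite{Hr2024} and the recent algorithms for satisfiability and hypercliques, see \cite{ALPPW2026,G2026} and the references there.
The symmetric case of our Lemma~\ref{lem:crossing} follows from Gaspers \cite[Lemma~15]{G2026}. We need unequal sizes and give a different proof, modelled on the Jacobi identity of the free boson vertex algebra \cite{FLM1988}.
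Independent products were embedded into a matrix product by Strassen \cite{S1987}. We use the construction of Ruzsa and Szemer\'edi \cite{RS1978} for this step.

\section{Multilevel Tensor Sketches}\label{sec:sketch}

In this section we approximate the polynomial kernel $\langle x,y\rangle^k$ on $\R^d$. The norm of a matrix or tensor is the Euclidean norm of its entries.

\subsection{Construction}

Fix integers $k,q\ge1$ and $b\ge\max(k,2)$, and put $D=b^q$ and $r_l=2^lb$.
Let $L$ be the smallest $l\ge1$ with $r_l\ge bd$ or $r_l>D$. Then $L\le\log_2D$, and $r_l\le\min(bd,D)$ for $l<L$.
For $j=1,\dots,k$ and $0\le l<L$, we draw independent matrices $S_{j,l}\in\R^{r_l\times bd}$ with iid $\mathcal N(0,1/r_l)$ entries. We set $S_{j,L}=I$ and obtain
\begin{equation}\label{eq:telescope}
I=S_{j,0}^\tT S_{j,0}+\sum_{l=1}^L\Delta_{j,l},\qquad
\Delta_{j,l}\coloneqq S_{j,l}^\tT S_{j,l}-S_{j,l-1}^\tT S_{j,l-1}.
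\end{equation}
Let $\lambda=(l_1,\dots,l_j)$ be a word of length $j\le k$ over $\{0,\dots,L\}$. Starting from the unit vector $v_0(x)=e_1\in\R^b$, we define for $i=1,\dots,j$
\[
g_i(x)=v_{i-1}(x)\otimes x,\qquad
v_i(x)=\begin{cases}S_{i,0}\,g_i(x)&\text{if }l_i=0,\\ e_1&\text{if }l_i>0.\end{cases}
\]
Further, we set
\[
\pi_j(x,y)=\prod_{i\le j,\ l_i>0}\langle g_i(x),\Delta_{i,l_i}g_i(y)\rangle,\qquad
K_\lambda(x,y)=\pi_j(x,y)\,\langle v_j(x),v_j(y)\rangle\,\langle x,y\rangle^{k-j}.
\]
So the letter $0$ compresses the current vector. Any other letter splits off a correction factor and starts a new vector.
The empty word gives $\langle x,y\rangle^k$. Since $\langle g_{j+1}(x),g_{j+1}(y)\rangle=\langle v_j(x),v_j(y)\rangle\langle x,y\rangle$, the identity \eqref{eq:telescope} yields
\begin{equation}\label{eq:children}
K_\lambda=\sum_{l=0}^LK_{(\lambda,l)}\qquad\text{for }j<k.
\end{equation}

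We call $r(\lambda)=\prod_{l_i>0}r_{l_i}$ the size of $\lambda$ and denote by $\Lambda$ the set of words of length $k$ and size at most $D$. The sketch is
\[
\tilde K=\sum_{\lambda\in\Lambda}K_\lambda.
\]
As $r_l>b$ for $l\geq1$, a word in $\Lambda$ has fewer than $q$ nonzero letters. In particular, $|\Lambda|\le(kL+1)^q$.

\begin{lemma}\label{lem:structure}
Let $\lambda\in\Lambda$. Then $\sum_na_nK_\lambda(x_n,y)$ is a multilinear form in the vectors
\[
v_k(y)\quad\text{and}\quad u_i(y)=\big(S_{i,l_i}g_i(y),\,S_{i,l_i-1}g_i(y)\big),\quad l_i>0,
\]
with coefficients independent of $y$. Each of these vectors has dimension at most $2bd$, and the product of their dimensions is at most $2^qbD$.
\end{lemma}
\begin{proof}
The $i$-th factor of $\pi_k(x,y)$ is the inner product of $u_i(y)$ with $(S_{i,l_i}g_i(x),-S_{i,l_i-1}g_i(x))$. This gives the first claim, with one Kronecker product per source as coefficients.
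If the letter $L$ occurs in $\lambda$, then $r_L\le D$ and hence $r_L\ge bd$. Therefore $u_i$ always has dimension at most $2\min(r_{l_i},bd)$.
\end{proof}

\subsection{Sketching Error}

The error is that of a Monte Carlo method with about $D$ samples. For us it is essential that it is proportional to the norm of the tensor $f$ below, and not only to $\|a\|_1$.

\begin{proposition}\label{prop:error}
Let $f=\sum_na_nx_n^{\otimes k}$ and $\|y\|\le1$. Then
\[
\Big(\E\Big|\sum_na_n\big(\tilde K(x_n,y)-\langle x_n,y\rangle^k\big)\Big|^2\Big)^{1/2}
\le e\,\big(\sqrt6\,(kL+1)\big)^q\,\frac{\|f\|}{\sqrt D}.
\]
\end{proposition}
\begin{proof}
Let $\Lambda'$ be the set of words of size larger than $D$ whose proper prefixes have size at most $D$. Repeated use of \eqref{eq:children} gives
$\langle x,y\rangle^k-\tilde K(x,y)=\sum_{\lambda\in\Lambda'}K_\lambda(x,y)$.
A word in $\Lambda'$ has at most $q$ nonzero letters and ends with one of them. Thus $|\Lambda'|\le(kL+1)^q$, and by Minkowski's inequality it suffices to prove
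\begin{equation}\label{eq:oneword}
\E\Big|\sum_na_nK_\lambda(x_n,y)\Big|^2\le\frac{e^2\,6^q\,\|f\|^2}{r(\lambda)}\qquad\text{for }\lambda=(l_1,\dots,l_j)\in\Lambda'.
\end{equation}
For $0\le i\le j$, put
\[
f_i=\sum_na_n\pi_i(x_n,y)\,v_i(x_n)\otimes x_n^{\otimes(k-i)},\qquad\Psi_i=\|f_i\|^2\|v_i(y)\|^2.
\]
Then $\Psi_0=\|f\|^2$. The sum in \eqref{eq:oneword} equals $\langle f_j,v_j(y)\otimes y^{\otimes(k-j)}\rangle$, so its square is at most $\Psi_j$.

We view $f_{i-1}$ as a matrix $H$ with $bd$ rows and write $g=g_i(y)$. Both are independent of the matrices $S_{i,l}$, and $\|H\|^2\|g\|^2\le\Psi_{i-1}$. By construction,
\[
\Psi_i=\|S_{i,0}H\|^2\|S_{i,0}\,g\|^2\quad\text{if }l_i=0,\qquad
\Psi_i=\|H^\tT\Delta_{i,l_i}g\|^2\quad\text{if }l_i>0.
\]
A matrix $S$ with $r$ rows and iid $\mathcal N(0,1/r)$ entries satisfies $\E\, S^\tT S=I$ and
\[
\E\|Sh\|^2\|Sg\|^2=\|h\|^2\|g\|^2+\frac{2\langle h,g\rangle^2}r,\qquad
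\E\langle h,(S^\tT S-I)g\rangle^2=\frac{\|h\|^2\|g\|^2+\langle h,g\rangle^2}r.
\]
We apply this to the columns $h$ of $H$. For $l_i=0$ we get $\E\Psi_i\le(1+2/b)\,\E\Psi_{i-1}$. For $l_i=l>0$ we get
$\E\Psi_i\le(2/r_l+2/r_{l-1})\,\E\Psi_{i-1}=(6/r_l)\,\E\Psi_{i-1}$.
Now \eqref{eq:oneword} follows from $(1+2/b)^k\le e^2$.
\end{proof}

\section{Fast Evaluation of Multilinear Forms}\label{sec:forms}

We count exact arithmetic operations in $\CC$.
Given a size parameter $D\ge2$, we say that a task has \emph{amortized cost} $H$ if for every $\eta>0$ there is a constant $C$ such that any number $M$ of inputs can be processed with at most
\[
C\,(M+D^C)\,D^\eta H
\]
operations, including all precomputations. Replacing $D$ by a fixed power of $D$ does not change this notion.
The goal of this section is the following theorem.

\begin{theorem}\label{thm:forms}
Let $T\colon\CC^{n_1}\times\dots\times\CC^{n_p}\to\CC$ be a multilinear form, given by its coefficients. Assume that $2\le n_i\le m$ and $n_1\cdots n_p\le D$. Then the evaluation of $T$ has amortized cost
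\[
\text{\rm(i)}\quad m+D^{16/27},\qquad\qquad\text{\rm(ii)}\quad m\,D^{243/488}.
\]
\end{theorem}

Note that $16/27<2/3$ and $243/488<0.498$.

\subsection{Two Arguments: Rectangular Matrix Products}

Let $\omega(\alpha,\beta,\gamma)$ be the exponent for multiplying an $n^\alpha\times n^\beta$ matrix by an $n^\beta\times n^\gamma$ matrix.
For every $\eta>0$, this product takes $O(n^{\omega(\alpha,\beta,\gamma)+\eta})$ operations. Moreover, the trilinear form $\operatorname{tr}(XYZ)$ of this format is a sum of that many products of three linear forms, which can be constructed in polynomial time.
The function $\omega$ is symmetric, homogeneous and subadditive, and $\omega(\alpha,\beta,\gamma)\ge\omega(\alpha,\beta,0)=\alpha+\beta$, see \cite{LR1983}.
We use the bound $\omega(1,1,t)\le1+t+\frac1{4t}$ for $t\ge1$ of Uzna\'nski \cite[Cor.~1.2]{U2026}, which builds on \cite{O2026}. In homogeneous form it reads
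\begin{equation}\label{eq:omega}
\omega(\alpha,\alpha,\beta)\le\alpha+\beta+\frac{\alpha^2}{4\beta}\qquad\text{for }0<\alpha\le\beta.
\end{equation}
The next lemma is standard.

\begin{lemma}\label{lem:thin}
Multiplying a fixed $n_1\times n_2$ matrix with $\min(n_1,n_2)\le D^{O(1)}$ by a vector has amortized cost $n_1+n_2$. The same holds for evaluating the corresponding bilinear form.
\end{lemma}
\begin{proof}
Cut the matrix into at most $(n_1+n_2)/n$ square blocks of side $n=\min(n_1,n_2)$, padded with zeros. By \eqref{eq:omega}, a block can be applied to $n^t$ vectors with $O(n^{1+1/t})$ operations per vector. Now take $t$ large.
\end{proof}

\subsection{Three Arguments: A Crossing Identity}

The array $\mathbf 1[i=i']\,\mathbf 1[k=k']$ has full rank as a matrix with row index $(i,k)$. It also has full rank with row index $(i,k')$.
Nevertheless, it is the sum of two arrays, each of which has much smaller rank in one of these two senses. We prove this in Appendix~\ref{app:crossing}.

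\begin{lemma}[Crossing Identity]\label{lem:crossing}
Let $a,c,c_1,c_2>0$ with $c_1^2+c_2^2=2(a^2+c^2)$. With $n^{O(1)}$ operations one can compute arrays $P,Q,P',Q'$ such that
\[
\mathbf 1[i=i']\,\mathbf 1[k=k']=\sum_{\mu=1}^{R_1}P_\mu(i,k)\,Q_\mu(i',k')+\sum_{\mu=1}^{R_2}P'_\mu(i,k')\,Q'_\mu(i',k)
\]
for all integers $1\le i,i'\le n^a$ and $1\le k,k'\le n^c$, where $R_j\le n^{c_j+o(1)}$ as $n\to\infty$.
\end{lemma}

We will take for $i$ the coordinate of the middle argument of a trilinear form. For $k$ we need an index that the two outer arguments share and the middle argument does not see. A single evaluation has no such index, but a suitably arranged batch has one.

\begin{proposition}\label{prop:three}
Let $a,c,c_1,c_2$ be as in Lemma~\ref{lem:crossing}, let $b_1,b_2>0$ and put
\[
\vartheta=\max_{j=1,2}\ \omega(c+c_j,\,2c,\,b_j)-2c.
\]
Let $T$ be a trilinear form on $\CC^{n_1}\times\CC^{n_0}\times\CC^{n_2}$ with $n_0\le n^a$ and $n_j\le mn^{b_j}$ for $j=1,2$, where $m\ge1$. Then the evaluation of $T$ has amortized cost $mn^\vartheta$, with size parameter $mn$.
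\end{proposition}
\begin{proof}
\textbf{Arranging the batch:}
We may assume that $n$ is large. Let $\ell=\lfloor n^c/3\rfloor$. Behrend's construction \cite{B1946} gives in polynomial time a set $S\subset\{1,\dots,\ell\}$ of size $\ell^{1-o(1)}$ in which $s+s'=2s''$ implies $s=s'=s''$.
We process the inputs in blocks $(x_\tau,u_\tau,z_\tau)_\tau$, indexed by the $n^{2c-o(1)}$ triples
\[
\tau=(p,p',k)=(t,\,t+s,\,t+2s),\qquad 1\le t\le\ell,\quad s\in S.
\]
Any two coordinates determine $\tau$. So we can set $X(p,k)=x_\tau$, $U(p,p')=u_\tau$ and $Z(p',k)=z_\tau$, and extend these arrays by zero to all indices up to $n^c$.
If $X(p,k)$, $U(p,p')$ and $Z(p',k)$ are all nonzero, then $p'-p$, $k-p'$ and $(k-p)/2$ lie in $S$. Hence they are equal, and $(p,p',k)$ is one of our triples. It follows that
\[
\Theta\coloneqq\sum_\tau T(x_\tau,u_\tau,z_\tau)
=\sum T_{h,i',h'}\,X_h(p,k)\,U_i(p,p')\,Z_{h'}(p',k')\,\mathbf 1[i=i']\,\mathbf 1[k=k'],
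\]
where the last sum runs over all indices.

\textbf{Splitting the sum:}
We insert Lemma~\ref{lem:crossing} and obtain $\Theta=\Theta_1+\Theta_2$ with
\[
\Theta_1=\sum_{(p',\mu)}\ \sum_{(p,k)}\ \sum_h
\Big[\sum_iU_i(p,p')P_\mu(i,k)\Big]\,X_h(p,k)\,
\Big[\sum_{i',k',h'}T_{h,i',h'}\,Q_\mu(i',k')\,Z_{h'}(p',k')\Big].
\]
The last bracket does not depend on $(p,k)$. Thus $\Theta_1$ is the trace of a product of three matrices, which are linear in $u$, $x$ and $z$, respectively. Their side lengths are at most $n^{c+c_1+o(1)}$, $n^{2c}$ and $mn^{b_1}$.
In the same way, $\Theta_2$ is such a trace over the indices $(p,\mu)$, $(p',k')$ and $h'$, with the roles of $X$ and $Z$ exchanged. Its side lengths are at most $n^{c+c_2+o(1)}$, $n^{2c}$ and $mn^{b_2}$.
Consequently, for every $\eta>0$ we can precompute in polynomial time matrices $A_1,A_0,A_2$ with $R=O(mn^{2c+\vartheta+\eta})$ rows such that
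\[
\sum_\tau T(x_\tau,u_\tau,z_\tau)=\sum_{\rho=1}^R(A_1x)_\rho\,(A_0u)_\rho\,(A_2z)_\rho\qquad\text{for all }x,u,z.
\]

\textbf{Recovering the single values:}
We compare the coefficients of $z$. This shows that $A_2^\tT(A_1x\odot A_0u)$ lists the linear forms $T(x_\tau,u_\tau,\cdot)$ for all $\tau$, where $\odot$ is the entrywise product. Applying them to the vectors $z_\tau$ gives the desired values.
Since $\vartheta\ge\max(b_1,b_2)$ and $\vartheta\ge\max(c_1,c_2)\ge a$, the three matrices have at most $mn^{2c+\vartheta}$ columns. They are the same for all blocks.
By Lemma~\ref{lem:thin}, a block has amortized cost $mn^{2c+\vartheta+\eta}$. It contains $n^{2c-o(1)}$ inputs, which proves the claim.
\end{proof}

\subsection{Many Arguments: Grouping}

A group of arguments can be replaced by its Kronecker product. Forming this product takes time linear in its dimension, which we call the dimension of the group.

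\begin{proof}[Proof of Theorem~\ref{thm:forms}]
\textbf{Part (i):}
We may assume $D=n_1\cdots n_p$. If $n_i\ge D^{11/27}$ for some $i$, we group all other arguments and use Lemma~\ref{lem:thin}.
Otherwise, let $j$ be minimal with $n_1\cdots n_j\ge D^{11/27}$. If this product is at most $D^{16/27}$, we split after $j$ and use Lemma~\ref{lem:thin} again.
In the remaining case, the three groups $\{i<j\}$, $\{j\}$ and $\{i>j\}$ all have dimension below $D^{11/27}$. After reordering, their dimensions are $D^{b_1},D^{b_2},D^a$ with
\begin{equation}\label{eq:region}
\tfrac{11}{27}\ge b_1\ge b_2\ge a,\qquad a+b_1+b_2=1.
\end{equation}
In particular, $\frac5{27}\le a\le\frac13$ and $b_1-b_2=2b_1+a-1\le a-\frac5{27}\le\frac89a$. We choose $c=a/2$ and $c_j=a\sigma_j$, where
\[
\sigma_1^2=\frac54-\frac{9(b_1-b_2)}{8a},\qquad\sigma_2^2=\frac54+\frac{9(b_1-b_2)}{8a}.
\]
Then $c_1^2+c_2^2=2(a^2+c^2)$. Moreover $\sigma_j\ge\frac12$, so that $c+c_j\ge a$. Subadditivity and \eqref{eq:omega} give
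\[
\omega(c+c_j,a,b_j)-a\le\omega(c+c_j,a,a)+b_j-2a
\le b_j+\frac{a\sigma_j^2}{\sigma_j+1/2}\le b_j+\frac{a(2+4\sigma_j^2)}9.
\]
The last step is equivalent to $(\sigma_j-1)^2(4\sigma_j+1)\ge0$. For both $j$, the right side equals
\[
\frac{b_1+b_2}2+\frac{7a}9=\frac12+\frac{5a}{18}\le\frac{16}{27}.
\]
So Proposition~\ref{prop:three} applies with $\vartheta\le16/27$ and with its parameter $m$ equal to one.
To make the constants independent of $(a,b_1,b_2)$, fix $\eta>0$. By compactness, there are finitely many triples in \eqref{eq:region} such that every triple in \eqref{eq:region} is componentwise at most $1+\eta$ times one of them. We use the proposition only for these triples, with $n=D^{1+\eta}$.

\textbf{Part (ii):}
We may assume $m\le D$. Let $n=D^{1/488}$. The middle argument is the longest initial group of dimension at most $n^8$, which may be empty. The other arguments have total dimension at most $mn^{480}$.
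Among them we take the longest initial group of dimension at most $mn^{240}$. If any arguments are left, this group has dimension larger than $n^{240}$. Hence the rest also has dimension at most $mn^{240}$.

We apply Proposition~\ref{prop:three} with $a=8$, $c=15$, $c_1=c_2=17$ and $b_1=b_2=240$. By convexity and \eqref{eq:omega},
\[
\omega(32,30,240)\le\tfrac{15}{16}\,\omega(32,32,240)+\tfrac1{16}\,\omega(32,0,240)
\le272+\tfrac{15}{16}\cdot\tfrac{1024}{960}=273.
\]
Thus $\vartheta\le243$.
\end{proof}

\section{Fast Kernel Summation via Sketching}\label{sec:summation}

From now on, comparisons, rounding, square roots, exponentials and the sampling of uniform or normal variables also count as single operations.

Let $\Delta\in(0,\infty]$. We call $F$ \emph{admissible for diameter $\Delta$} if
\begin{equation}\label{eq:admissible}
F(r)=\varphi(r^2)+\int_0^\infty e^{-tr^2}\dx\mu(t),\qquad
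\int_0^\infty(t^\kappa+t^{-\kappa})\dx|\mu|(t)<\infty,
\end{equation}
for some $\kappa>0$, a signed measure $\mu$ and an entire function $\varphi$, where $\varphi=0$ if $\Delta=\infty$.
The Gaussian, Laplacian and Mat\'ern kernels are admissible for $\Delta=\infty$. The Riesz kernels, including the negative distance kernel, and the thin plate spline kernel are admissible for every finite $\Delta$, see Appendix~\ref{app:kernels}.
The algorithm uses polylogarithmically many expansion coefficients which depend only on $F$ and $\eps$. We regard them as given.

\begin{theorem}[Cost and Error Bounds]\label{thm:main}
For every $\eta>0$ there is a constant $C$ with the following property.
Let $F$ be admissible for diameter $\Delta$, let $\eps\in(0,\frac12)$, and let $x_1,\dots,x_N,y_1,\dots,y_M\in\R^d$ form a set of diameter at most $\Delta$.
Then, for any $w\in\R^N$, a randomized algorithm computes $\tilde s_1,\dots,\tilde s_M$ with
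\[
\E|\tilde s_m-s_m|^2\le\eps^2\|w\|_1^2\qquad\text{for all }m
\]
in $O\big(N+(M+\eps^{-C})\,\eps^{-\eta}H(d,\eps)\big)$ operations, where
\[
H(d,\eps)=\min\big\{d+\eps^{-32/43},\ d\,\eps^{-486/731}\big\}.
\]
The implied constant depends only on $F$, $\Delta$ and $\eta$.
\end{theorem}

This implies \eqref{eq:intro}, since $32/43<0.745$, $486/731<0.665$ and $d\eps^{-\eta}\le d^{1+2\eta}+\eps^{-1/2-\eta}$.
As usual, medians over $O(\log(M/\delta))$ independent runs make all $M$ errors at most $2\eps\|w\|_1$ with probability $1-\delta$.

In the proof, amortized costs refer to the size parameter $1/\eps$, and ``error'' means the root mean square error at a fixed target.
The notation $\tilde O$ hides powers of $\log(1/\eps)$ that may depend on $F$, $\Delta$ and $\eta$.
It suffices to reach the error $\tilde O(\eps)$, because we can run the algorithm with a small multiple of $\eps^{1+\eta}$ in place of $\eps$.

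We normalize $\|w\|_1=1$. As a first step, we draw $N_0=\lceil\eps^{-2}\rceil$ sources with probabilities $|w_n|$ and give each draw the weight $\operatorname{sign}(w_n)/N_0$. This takes $O(N+\eps^{-4})$ operations. It causes the error $O(\eps)$, since $F$ is bounded on the occurring distances.
So we may assume that there are at most $N_0$ sources. In particular, any precomputation with $d\eps^{-O(1)}$ operations is affordable.

\subsection{Polynomial Kernels: Sampling and Sketching}

\begin{algorithm}[t]
\begin{algorithmic}
\State Input: sources $x_n$, weights $a_n$, targets $y_m$, degree $k$, parameters $P,b,q$.
\State Draw $P$ indices with probabilities $|a_n|/\|a\|_1$.
\State Form $a'$ by adding $\operatorname{sign}(a_n)\|a\|_1/P$ to $a'_n$ for each draw of $n$.
\State Compute $t_m=\sum_na'_n\langle x_n,y_m\rangle^k$ for all $m$ by Lemma~\ref{lem:thin}.
\State Draw the matrices $S_{j,l}$ from Section~\ref{sec:sketch}.
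\For{$\lambda\in\Lambda$}
\State Compute the vectors from Lemma~\ref{lem:structure} for all targets by Lemma~\ref{lem:thin}.
\State Add $\sum_n(a_n-a'_n)K_\lambda(x_n,y_m)$ to $t_m$ for all $m$ by Theorem~\ref{thm:forms}.
\EndFor
\State Output: $t_1,\dots,t_M$.
\end{algorithmic}
\caption{Fast summation for polynomial kernels}
\label{alg:poly}
\end{algorithm}

\begin{proposition}\label{prop:poly}
Let $k=\tilde O(1)$, $\|a\|_1\le1$ and $\|x_n\|\le1$ for $n\le N_0$. Then $\sum_na_n\langle x_n,y\rangle^k$ can be estimated for $\|y\|\le1$ with error $\tilde O(\eps)$ at amortized cost $H(d,\eps)$.
\end{proposition}
\begin{proof}
The cases $k=0$ and $a=0$ are trivial. Let $\theta$ be $16/27$ or $243/488$, and let $q$ be a large constant. We run Algorithm~\ref{alg:poly} with
\[
b=\max\big\{k,\,2,\,\lceil\eps^{-2/((1+\theta)q)}\rceil\big\},\qquad D=b^q,\qquad P=\lceil D^\theta\rceil.
\]
\textbf{Error:}
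The tensor $\sum_na'_nx_n^{\otimes k}$ is the average of $P$ independent tensors of norm at most one, each with mean $\sum_na_nx_n^{\otimes k}$. Hence $f=\sum_n(a_n-a'_n)x_n^{\otimes k}$ satisfies $\E\|f\|^2\le1/P$.
We condition on $a'$ and apply Proposition~\ref{prop:error}. The error is $\tilde O((PD)^{-1/2})=\tilde O(D^{-(1+\theta)/2})=\tilde O(\eps)$.

\textbf{Cost:}
The sampled sources have amortized cost $d+kP$. There are $\tilde O(1)$ words $\lambda$, and the coefficients of their forms are precomputed with $d\eps^{-O(1)}$ operations.
For each word, the vectors from Lemma~\ref{lem:structure} are obtained by applying at most $2k$ fixed matrices with $bd$ columns and at most $\min(bd,D)$ rows. This has amortized cost $kbd$.
By Theorem~\ref{thm:forms}, the forms have amortized cost $bd+(bD)^\theta$ for $\theta=16/27$ and $bd\,(bD)^\theta$ for $\theta=243/488$.
Finally, $b=O(\eps^{-2/q})$ and $D^\theta=O(\eps^{-2\theta/(1+\theta)})$, where $2\theta/(1+\theta)$ equals $32/43$ and $486/731$, respectively. As $q$ is arbitrary, the claim follows.
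\end{proof}

\begin{remark}[Role of the Crossing Identity]
With Lemma~\ref{lem:thin} in place of Theorem~\ref{thm:forms}, the same proof works with $\theta=2/3$ and $\theta=1/2$. This gives the exponents $4/5$ and $2/3$ from the introduction.
To get below $2/3$, the recent bound \eqref{eq:omega} is not needed. The classical limit $\omega(1,1,t)-t\to1$ from \cite{LR1983} implies Lemma~\ref{lem:thin}. It also gives $\vartheta\le b_1+2+o(1)$ for $b_1=b_2\to\infty$ in part (ii), and this is less than half of $2b_1+8$.
\end{remark}

\subsection{Gaussian Kernel: Localization}

The Taylor series of the Gaussian kernel is short only on small balls. We therefore assign each target to a nearby source, using the hash functions from \cite{DIIM2004}.

\begin{proposition}\label{prop:gauss}
Let $t>0$ and $\|w\|_1\le1$. For arbitrary points in $\R^d$, the sum $\sum_{n\le N_0}w_ne^{-t\|x_n-y\|^2}$ can be estimated with error $\tilde O(\eps)$ at amortized cost $H(d,\eps)$, uniformly in $t$.
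\end{proposition}
\begin{proof}
By scaling the points we may assume $t=\frac12$. Put $\rho=\sqrt{2\log(1/\eps)}$, $J=\lceil\log_2(4N_0)\rceil$, $W=4J\rho$ and $R=2W$.

\textbf{Finding a center:}
For independent $\xi_j\sim\mathcal N(0,I)$ and uniform $\beta_j\in[0,1]$, the cell of $x$ is the vector $(\lfloor\langle\xi_j,x\rangle/W+\beta_j\rfloor)_{j\le J}$.
Two points at distance at most $\rho$ lie in different cells with probability at most $J\rho/W=\frac14$.
If $\|x-y\|>R$, then $|\langle\xi_j,x-y\rangle|<W$ has probability at most $\frac12$. So $x$ and $y$ share a cell with probability at most $2^{-J}\le1/(4N_0)$.
We sort the sources by cells. For a target $y$, we look up one source in its cell and accept it as center if its distance to $y$ is at most $R$.
If some source lies within distance $\rho$ of $y$, this succeeds with probability at least $\frac12$.

We make $\lceil2\log_2(1/\eps)\rceil$ independent attempts, which takes $\tilde O(d)$ operations per point. If all of them fail, we output zero.
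This contributes at most $\eps^2$ to the mean square error. Indeed, either no source lies within distance $\rho$ and the sum is at most $\eps$ in absolute value, or the failure has probability at most $\eps^2$.

\textbf{Expansion around the center:}
We treat the targets with the same center together and move this center to the origin. Sources with $\|x_n\|>2R$ have distance more than $R\ge\rho$ from these targets. Dropping them changes the sum by at most $\eps$. For the other sources we use
\[
e^{-\|x-y\|^2/2}=\sum_{k=0}^\infty\psi_k(x)\psi_k(y)\Big\langle\frac x{\|x\|},\frac y{\|y\|}\Big\rangle^k,\qquad
\psi_k(x)=\frac{\|x\|^k}{\sqrt{k!}}\,e^{-\|x\|^2/2}\le1,
\]
where $0/\|0\|\coloneqq0$. For $k\ge4eR^2$, the $k$-th term is bounded by $(2R^2)^k/k!\le2^{-k}$. Hence $\tilde O(1)$ terms give the accuracy $\eps$.
We estimate each of them by Proposition~\ref{prop:poly} with $a_n=w_n\psi_k(x_n)$ and fresh randomness.
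There are at most $N_0$ centers, so treating them separately only enlarges the constant $C$.
\end{proof}

\subsection{General Radial Kernels: Decomposition}

It remains to approximate $F$ by a short sum of Gaussians and powers. Such approximations are well known, see, e.g., \cite{BM2010}. We include an argument that also controls the coefficients.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{The integral:}
By \eqref{eq:admissible}, the measure $|\mu|$ has mass $O(\eps)$ outside of $[\eps^{1/\kappa},\eps^{-1/\kappa}]$. We cover this range by $O(\log(1/\eps))$ disjoint intervals $[\tau,2\tau)$.
On each of them we interpolate $t\mapsto e^{-tr^2}$ at $J=\lceil\log_4(1/\eps)\rceil$ Chebyshev nodes. For every $r\ge0$, the interpolation error is at most
\[
2\Big(\frac\tau4\Big)^J\,\frac{r^{2J}e^{-\tau r^2}}{J!}\le2\cdot4^{-J}\le2\eps.
\]
Integration against $\mu$ yields a combination of $\tilde O(1)$ Gaussians with uniform error $O(\eps)$.
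The absolute sum of its coefficients is at most the total mass of $|\mu|$ times the Lebesgue constant $O(1+\log J)$. We apply Proposition~\ref{prop:gauss} to each Gaussian.

\textbf{The entire part:}
Let $\Delta<\infty$ and $B=1+\Delta^2$. After a translation, all points have norm at most $\Delta$. Then
\[
\tilde x=\big(\|x\|^2,\,1,\,\sqrt2\,x\big)/B,\qquad\tilde y=\big(1,\,\|y\|^2,\,-\sqrt2\,y\big)/B
\]
lie in the unit ball of $\R^{d+2}$, and $\|x-y\|^2=B^2\langle\tilde x,\tilde y\rangle$.
The Taylor coefficients of the entire function $\varphi(B^2\,\cdot)$ are $O(2^{-k})$. So $O(\log(1/\eps))$ applications of Proposition~\ref{prop:poly} suffice.

By Minkowski's inequality, the total error is $\tilde O(\eps)$.
\end{proof}

\subsection{Negative Distance Kernel: Relative Error}

For the negative distance kernel with nonnegative weights, we can drop the diameter bound and obtain relative accuracy.

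\begin{corollary}
Let $K(x,y)=-\|x-y\|$ and $w_n\ge0$. For arbitrary points, one can compute $\tilde s_m$ with $\E|\tilde s_m-s_m|^2\le\eps^2s_m^2$ for all $m$. The cost is as in Theorem~\ref{thm:main}, with $Nd$ in place of $N$.
\end{corollary}
\begin{proof}
Apart from trivial cases, we can normalize $\sum_nw_n=1$, $\sum_nw_nx_n=0$ and $\sum_nw_n\|x_n\|=1$.
Jensen's inequality gives $|s_m|\ge\|y_m\|$, and the triangle inequality gives $|s_m|\ge1-\|y_m\|$. Hence $|s_m|\ge\frac12\max(1,\|y_m\|)$.
For targets with $\|y_m\|>1/\eps$ we output $-\|y_m\|$, with error at most $1\le\eps|s_m|$.
Sources with $\|x_n\|>1/\eps$ have total weight at most $\eps$. For them we replace $\|x_n-y_m\|$ by $\|x_n\|$, with total error at most $\eps\|y_m\|$.

We split the remaining points into $O(\log(1/\eps))$ shells. Shell $0$ is the unit ball, and shell $j\ge1$ is given by $2^{j-1}<\|x\|\le2^j$. The sources in shell $j$ have total weight at most $2^{1-j}$.
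For these sources and the targets in shell $i$, we divide all points by $2^{\max(i,j)}$ and apply Theorem~\ref{thm:main}. The resulting error is at most $\eps\,2^{\max(i,j)}2^{1-j}\le\eps\,2^{i+1}\le8\eps|s_m|$.
Summing over $j$ gives the relative error $\tilde O(\eps)$, which suffices as before.
\end{proof}

\section{Conclusions}\label{sec:concl}

For large sets of targets, the cost of kernel summation per point is sublinear in $1/\eps$ in every dimension. With the exponent $0.745$, the dimension enters only through an almost linear additive term. With a factor $d$, the exponent drops to $0.665$.
Hence neither the Monte Carlo rate, nor the size of optimal coresets, nor the square-root cost of multipoint evaluation determines the complexity of the problem.

\paragraph{Limitations}
The results are asymptotic. The constant $C$ is very large, the algorithm relies on fast matrix multiplication, and we have not studied rounding errors. We do not expect it to compete with slicing at practical sizes, and we report no experiments.
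The crossing identity lowers the first exponent from $0.8$ to $0.745$, but the second one only from $2/3$ to $0.665$. We have no matching lower bounds.
In particular, we could not decide whether the cost $d^{O(1)}\eps^{-\eta}$ per target is possible for every $\eta>0$. We also could not decide whether, for $M=N$ and $d=N^{o(1)}$, every inverse-polynomial accuracy can be reached in time $N^{2-\delta}$ for some $\delta>0$.

\appendix

\section{Proof of Lemma~\ref{lem:crossing}}\label{app:crossing}

Let $p(e)$ be the number of partitions of $e$. By the Hardy--Ramanujan formula, $\log p(e)\sim\pi\sqrt{2e/3}$.
Put $\ell=\frac3{2\pi^2}\log^2n$, and let $A$ and $C$ be the smallest positive integers with $p(A)\ge n^a$ and $p(C)\ge n^c$. Then $A\sim a^2\ell$ and $C\sim c^2\ell$. We set
\[
E_1=\lfloor c_1^2\ell\rfloor,\qquad E_2=2(A+C)-1-E_1\sim c_2^2\ell,\qquad R_j=\sum_{e\le E_j}p(e)=n^{c_j+o(1)}.
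\]
The identity will be the residue theorem for an array of rational functions with three poles.

\medskip\noindent\textbf{The array.}
Take variables $\alpha_m,\beta_m$ for $1\le m\le A$ and $\gamma_m,\delta_m$ for $1\le m\le C$. A variable with index $m$ has weight $m$, and we put $\gamma_m=\delta_m=0$ for $m>C$. For $j\in\mathbb Z$, let
\[
\alpha^{(j)}=\sum_{m=1}^A\binom jm z^{j-m}\alpha_m,\qquad\beta^{(j)}=\sum_{m=1}^A\binom jm\beta_m.
\]
Further, define
\begin{align*}
B(z)&=\sum_{m,m'=1}^A(-1)^{m'}\,\frac{(m+m'-1)!}{m!\,m'!}\,\frac{\alpha_m\beta_{m'}}{(1-z)^{m+m'}},\\
V(z)&=B(z)+\sum_{j=1}^C\frac1j\Big(\gamma_j\delta_j+\gamma_j\alpha^{(-j)}+\gamma_j\beta^{(-j)}+\delta_j\alpha^{(j)}+\delta_j\beta^{(j)}\Big).
\end{align*}
Let $\Phi(z)$ be the part of $\exp V(z)$ of weight $A$ in $\alpha$, $A$ in $\beta$, $C$ in $\gamma$ and $C$ in $\delta$.
Its coefficients form an array of format $p(A)\times p(A)\times p(C)\times p(C)$. We denote the four indices by $i,i',k,k'$, in this order.
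Only finitely many terms of the exponential series contribute. So the entries are rational functions of $z$ with poles at most at $0$, $1$ and $\infty$.

\medskip\noindent\textbf{The pole at $1$.}
Only $B$ is singular at $1$. A product of terms of $B$ has a pole whose order is its total weight in $\alpha$ and $\beta$. Therefore
\begin{equation}\label{eq:pole1}
\lim_{z\to1}(z-1)^{2A}\,\Phi(z)_{i,i',k,k'}=G_{i,i'}\,G'_{k,k'},
\end{equation}
where $G$ is the part of weight $(A,A)$ of $\exp B(0)$, and $G'$ is the part of weight $(C,C)$ of $\exp(\sum_j\gamma_j\delta_j/j)$.
The matrix $G'$ is diagonal with positive diagonal entries.

We claim that $G$ is invertible as well. The substitution $\beta_m\mapsto(-1)^m\beta_m$ multiplies $G$ by $(-1)^A$ and turns $B(0)$ into $\alpha^\tT\Gamma\beta$ with
\[
\Gamma_{m,m'}=\int_0^\infty\frac{x^m}{m!}\,\frac{x^{m'}}{m'!}\,\frac{e^{-x}}x\dx x.
\]
This Gram matrix is positive definite. In multi-index notation, $\exp(\alpha^\tT\Gamma\beta)=\sum_\nu(\Gamma^{1/2}\alpha)^\nu(\Gamma^{1/2}\beta)^\nu/\nu!$.
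The polynomials $(\Gamma^{1/2}\alpha)^\nu$ with $|\nu|\le A$ are a basis of the polynomials of degree at most $A$. So the coefficient matrix of $\exp(\alpha^\tT\Gamma\beta)$ on the monomials of degree at most $A$ is positive definite. It contains $(-1)^AG$ as a principal submatrix, which proves the claim.

\medskip\noindent\textbf{The poles at $0$ and $\infty$.}
The coefficient of $\alpha_m\beta_{m'}$ in $B(z)$ is $\frac1{m!\,m'!}\partial_s^m\partial_t^{m'}[-\log(t-s)]$ at $(s,t)=(z,1)$.
Up to a function of one variable, $-\log(t-s)$ equals $\sum_{j\ge1}(s/t)^j/j$ for $|s|<|t|$ and $\sum_{j\ge1}(t/s)^j/j$ for $|s|>|t|$.
Hence $B=\sum_j\alpha^{(j)}\beta^{(-j)}/j$ for $|z|<1$ and $B=\sum_j\alpha^{(-j)}\beta^{(j)}/j$ for $|z|>1$. This gives
\begin{align}
V&=\sum_{j\ge1}\frac1j\Big(\gamma_j\alpha^{(-j)}+\delta_j\beta^{(j)}+\big(\gamma_j+\alpha^{(j)}\big)\big(\delta_j+\beta^{(-j)}\big)\Big),&&0<|z|<1,\label{eq:inner}\\
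V&=\sum_{j\ge1}\frac1j\Big(\delta_j\alpha^{(j)}+\gamma_j\beta^{(-j)}+\big(\delta_j+\alpha^{(-j)}\big)\big(\gamma_j+\beta^{(j)}\big)\Big),&&|z|>1.\label{eq:outer}
\end{align}
We expand the exponential of the last products in \eqref{eq:inner}. Then $\exp V$ becomes a sum over all partitions $\lambda=(\lambda_1,\lambda_2,\dots)$. The term of $\lambda$ is
\[
\exp\Big(\sum_j\gamma_j\alpha^{(-j)}/j\Big)\prod_h\big(\gamma_{\lambda_h}+\alpha^{(\lambda_h)}\big)
\]
times a series in $\beta,\delta$ which does not depend on $z$.
If $z$ gets weight one, the displayed factor is homogeneous of weight $|\lambda|$. So its part of weight $A$ in $\alpha$ and $C$ in $\gamma$ is $z^{|\lambda|-A-C}$ times a polynomial in $\alpha,\gamma$.
We conclude that
\[
\Phi(z)=\sum_{e\ge0}z^{e-A-C}\,\Phi_e\qquad\text{for }0<|z|<1,
\]
where $\Phi_e$ has rank at most $p(e)$ as a matrix with row index $(i,k)$.

For \eqref{eq:outer}, the corresponding factor is $\exp(\sum_j\delta_j\alpha^{(j)}/j)\prod_h(\delta_{\lambda_h}+\alpha^{(-\lambda_h)})$. It is homogeneous of weight $-|\lambda|$ if $\delta_j$ is counted with weight $-j$. Thus
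\[
\Phi(z)=\sum_{e\ge0}z^{C-A-e}\,\Phi'_e\qquad\text{for }|z|>1,
\]
where $\Phi'_e$ has rank at most $p(e)$ as a matrix with row index $(i,k')$.

\medskip\noindent\textbf{The residue theorem.}
Let $t=A+C-1-E_1$ and $\Omega(z)=z^t(z-1)^{2A-1}\Phi(z)$. By \eqref{eq:pole1}, the residue of $\Omega$ at $1$ is $G_{i,i'}G'_{k,k'}$.
It equals the coefficient of $z^{-1}$ in the expansion of $\Omega$ for $|z|>1$, minus that in the expansion for $0<|z|<1$.
The factor $z^t(z-1)^{2A-1}$ contains only the powers $z^t,\dots,z^{t+2A-1}$.
So the inner coefficient is a combination of the $\Phi_e$ with $e\le A+C-1-t=E_1$. The outer one is a combination of the $\Phi'_e$ with $e\le A+C+t=E_2$.
Their ranks, with row index $(i,k)$ and $(i,k')$, are therefore at most $R_1$ and $R_2$.

We apply $G^{-1}$ in the index $i'$ and $G'^{-1}$ in the index $k'$, and restrict the indices to the required ranges. This increases neither rank and gives the identity.
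Finally, there are $n^{O(1)}$ monomials of weights at most $(A,A,C,C)$, and their coefficients in the powers of $V$ are rational functions of degree $O(A+C)$. Hence both summands can be computed, and factored by Gaussian elimination, with $n^{O(1)}$ operations.\hfill$\Box$

\section{Admissible Kernels}\label{app:kernels}

We verify \eqref{eq:admissible}. For the Gaussian kernel, $\mu$ is a point mass.

\paragraph{Mat\'ern and Laplacian Kernel}
The Mat\'ern kernel with parameters $\nu,\beta>0$ has the basis function
\[
F(r)=\frac1{\Gamma(\nu)}\int_0^\infty\exp\Big(-\frac{\nu r^2}{2\beta^2s}\Big)s^{\nu-1}e^{-s}\dx s.
\]
So $\varphi=0$, and $\mu$ is the image of the Gamma distribution under $s\mapsto\nu/(2\beta^2s)$. Any $\kappa<\nu$ works. The Laplacian kernel is the case $\nu=\frac12$.

\paragraph{Riesz Kernel}
For $0<s<2$ we have
\[
-r^s=\frac{s/2}{\Gamma(1-s/2)}\int_0^\infty\big(e^{-tr^2}-1\big)\,t^{-1-s/2}\dx t.
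\]
The integral over $[0,1]$ is an entire function of $r^2$. The rest is a constant plus an integral as in \eqref{eq:admissible}, with any $\kappa<s/2$.

\paragraph{Thin Plate Spline Kernel}
With $u=r^2$ we have $r^2\log r=\frac12u\log u$. The function $u\log u-\int_1^\infty e^{-tu}t^{-2}\dx t$ has the second derivative $(1-e^{-u})/u$, so it extends to an entire function. Any $\kappa<1$ works.

\begin{thebibliography}{99}\small

\bibitem{AKK2020} T.~D. Ahle, M.~Kapralov, J.~B.~T. Knudsen, R.~Pagh, A.~Velingker, D.~P. Woodruff, and A.~Zandieh. Oblivious sketching of high-degree polynomial kernels. In \emph{SODA}, 2020.

\bibitem{ALPPW2026} J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

\bibitem{B1946} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32:331--332, 1946.

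\bibitem{BM2010} G.~Beylkin and L.~Monz\'on. Approximation by exponential sums revisited. \emph{Appl. Comput. Harmon. Anal.}, 28:131--149, 2010.

\bibitem{CKNS2020} M.~Charikar, M.~Kapralov, N.~Nouri, and P.~Siminelakis. Kernel density estimation through density constrained near neighbor search. In \emph{FOCS}, 2020.

\bibitem{CKW2024} M.~Charikar, M.~Kapralov, and E.~Waingarten. A quasi-Monte Carlo data structure for smooth kernel evaluations. In \emph{SODA}, 2024.

\bibitem{CS2017} M.~Charikar and P.~Siminelakis. Hashing-based-estimators for kernel density in high dimensions. In \emph{FOCS}, 2017.

\bibitem{DIIM2004} M.~Datar, N.~Immorlica, P.~Indyk, and V.~S. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In \emph{SoCG}, 2004.

\bibitem{FLM1988} I.~Frenkel, J.~Lepowsky, and A.~Meurman. \emph{Vertex Operator Algebras and the Monster}. Academic Press, 1988.

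\bibitem{G2026} S.~Gaspers. A refutation of \#ETH via ring CSPs, and its algorithmic consequences. arXiv:2612.34699, 2026.

\bibitem{GR1987} L.~Greengard and V.~Rokhlin. A fast algorithm for particle simulations. \emph{J. Comput. Phys.}, 73:325--348, 1987.

\bibitem{GS1991} L.~Greengard and J.~Strain. The fast Gauss transform. \emph{SIAM J. Sci. Stat. Comput.}, 12:79--94, 1991.

\bibitem{HNT2016} A.-L. Haji-Ali, F.~Nobile, and R.~Tempone. Multi-index Monte Carlo: when sparsity meets sampling. \emph{Numer. Math.}, 132:767--806, 2016.

\bibitem{H2024} J.~Hertrich. Fast kernel summation in high dimensions via slicing and Fourier transforms. arXiv:2401.08260, 2024.

\bibitem{HJQ2024} J.~Hertrich, T.~Jahn, and M.~Quellmalz. Fast summation of radial kernels via QMC slicing. In \emph{ICLR}, 2025.

\bibitem{Hr2024} P.~Hrube\v s. A subquadratic upper bound on sum-of-squares composition formulas. In \emph{CCC}, 2024.

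\bibitem{LR1983} G.~Lotti and F.~Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 23:171--185, 1983.

\bibitem{MSW2026} S.~Mahabadi, S.~Silwal, and T.~Wagner. Random Fourier features in near-linear time. arXiv:2610.14751, 2026.

\bibitem{NZ2004} M.~N\"usken and M.~Ziegler. Fast multipoint evaluation of bivariate polynomials. In \emph{ESA}, 2004.

\bibitem{O2026} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem{PS1973} M.~S. Paterson and L.~J. Stockmeyer. On the number of nonscalar multiplications necessary to evaluate polynomials. \emph{SIAM J. Comput.}, 2:60--66, 1973.

\bibitem{PP2013} N.~Pham and R.~Pagh. Fast and scalable polynomial kernels via explicit feature maps. In \emph{KDD}, 2013.

\bibitem{PT2020} J.~M. Phillips and W.~M. Tai. Near-optimal coresets of kernel density estimates. \emph{Discrete Comput. Geom.}, 63:867--887, 2020.

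\bibitem{RR2007} A.~Rahimi and B.~Recht. Random features for large-scale kernel machines. In \emph{NIPS}, 2007.

\bibitem{RS1978} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, pages 939--945. North-Holland, 1978.

\bibitem{S1987} V.~Strassen. Relative bilinear complexity and matrix multiplication. \emph{J. Reine Angew. Math.}, 375/376:406--443, 1987.

\bibitem{U2026} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\bibitem{W2026} T.~Wagner. New bounds for kernel sums via fast spherical embeddings. In \emph{ICML}, 2026. arXiv:2605.01263.

\end{thebibliography}

\end{document}
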